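# The Greene–Wu conjecture on bounded harmonic functions is false in every dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $n\ge4$ we construct a complete metric on $\mathbb R^n$ with sectional curvature at most $-1$ on which every positive harmonic function is constant. The curvature can be made to tend to $-\infty$ as fast as desired. In dimension three we obtain the same conclusion under any prescribed negative upper curvature bound that tends to zero, however slowly.

## 1. Introduction

Let $M$ be a Cartan–Hadamard manifold, that is, a complete simply connected Riemannian manifold of nonpositive sectional curvature. Let $\rho$ be the distance to a fixed point.

**Conjecture** (Greene–Wu [GW]; see [ATU, Conjecture 1.2] and [N]). *If $\operatorname{Sec}\le -c/\rho^2$ outside a compact set for some $c>0$, then $M$ carries a nonconstant bounded harmonic function.*

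Arnaudon, Thalmaier and Ulsamer [ATU] stress that this was unknown even when $\operatorname{Sec}\le-1$. Under that hypothesis Wu [W, p. 139] asked whether there are even global coordinates consisting of bounded harmonic functions.

**Previous results.** The conjecture holds for surfaces; see [N] for a sharp result. Anderson [A] and Sullivan [S] solved the Dirichlet problem at infinity under pinched negative curvature, and Anderson and Schoen [AS] identified the Martin boundary in that case. Choi [C] replaced the lower curvature bound by a convexity condition. Hsu [H] solved the problem when $-Ce^{(2-\eta)\rho}\le\operatorname{Sec}\le-1$ with $\eta>0$. He also solved it when $-C\rho^{2\beta}\le \operatorname{Sec}\le-\alpha(\alpha-1)/\rho^2$ at infinity, with $\alpha>\beta+2>2$.

Ancona [An] and Borbély [B] constructed examples with $\operatorname{Sec}\le -1$ on which the Dirichlet problem at infinity is not solvable. These examples still carry nonconstant bounded harmonic functions, and [ATU] determines all of them for Borbély's manifold. Benjamini and Cao [BC] constructed simply connected Liouville manifolds with positive spectrum, without the curvature hypothesis. A recent preprint [O] constructs, in some large dimension, a Kähler Cartan–Hadamard manifold with $\operatorname{Sec}\le-1$ and no nonconstant bounded *holomorphic* function. That conclusion does not exclude bounded harmonic functions.

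**The new result.** Write $\operatorname{Rm}$ for the curvature operator, normalized so that $\operatorname{Rm}\le-\kappa$ implies $\operatorname{Sec}\le-\kappa$.

**Theorem 1.** *Let $n\ge3$ and let $\kappa:[0,\infty)\to(0,\infty)$ be continuous. If $n=3$, assume that $\kappa(\rho)\to0$ as $\rho\to\infty$. Then there is a smooth complete metric on $\mathbb R^n$ with $\operatorname{Rm}\le-\kappa(\rho)$ on which every positive harmonic function is constant.*

In particular, all bounded harmonic functions are constant, Brownian motion has trivial invariant $\sigma$-field, and the Martin boundary is a single point. Thus:

- The Greene–Wu conjecture is false in every dimension $n\ge3$, for every $c$.
- For $n\ge4$, no radial upper curvature bound at all forces a nonconstant bounded harmonic function. In particular, Wu's question has a negative answer.

The theorem does not decide whether the stronger hypothesis $\operatorname{Sec}\le-1$ suffices in dimension three.

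**Outline.** We enlarge a negatively curved ball by a shell that forces $u(p)\le C_nu(q)$ for two given points and all positive harmonic functions $u$. Part of the shell is a warped product of a rectangle with an $(n-2)$-torus. As in [An, B, ATU], the warping functions steer Brownian motion in the rectangle.

The new point is that they can *focus* it: paths from arbitrarily distant starting points pass through one square with a universal Harnack constant. For $n\ge4$, one circle factor pushes the paths onto a curve and a second slides them along it. For $n=3$, we carry the paths in a beam of bounded width to a region where the curvature is negligible at that width. Focusing does not affect the torus coordinates, so we choose those coordinates in advance to make this harmless.

Throughout, $S=S^{n-1}$ and $\mathbb T=(\mathbb R/\mathbb Z)^{n-2}$. Functions on compact domains are smooth up to the boundary.

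## 2. Reduction to one extension step

A *$\kappa$-ball of radius $R_0$* is the ball $\{|z|\le R_0\}\subset\mathbb R^n$ with a smooth metric that has the form $d\rho^2+g_\rho$ in polar coordinates and satisfies $\operatorname{Rm}<-\kappa(\rho)$. Then $\rho=|z|$ is the distance to the origin, and the Jacobi equation gives $\partial_\rho g_\rho>0$.

**Proposition 2.** *There is a constant $C_n$, depending only on $n$, with the following property. Let $p,q$ be interior points of a $\kappa$-ball $\Omega$ of radius $R_0$. Then $\Omega$ extends to a $\kappa$-ball of radius at least $R_0+1$ on which every positive harmonic function satisfies $u(p)\le C_nu(q)$.*

*Proof of Theorem 1.* Choose a sequence $(p_j,q_j)$ dense in $\mathbb R^n\times\mathbb R^n$ with $|p_j|,|q_j|<j$. Start from a ball of radius $1$ and sufficiently negative constant curvature, and apply Proposition 2 to these pairs in turn. This gives a smooth metric on $\mathbb R^n$, which is complete because $\rho$ is proper.

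By continuity, every positive harmonic function satisfies $\sup u\le C_n\inf u$. Apply this to $u-\inf u+\varepsilon$ and let $\varepsilon\to0$. ∎

The rest of the paper proves Proposition 2.

## 3. Three local lemmas

**Lemma 3 (profiles).** *Let $s_0<s_*$ and $C_0\ge1$. For all large $\Lambda$ there is a smooth $F=F_\Lambda:\mathbb R\to[1,\infty)$ such that, with $b=F'/F$:*

1. *$F=1$ on $(-\infty,s_0]$, and $F''\ge C_0F'\ge0$ everywhere;*
2. *$b\to\infty$ as $\Lambda\to\infty$, uniformly on compact subsets of $(s_0,s_*]$;*
3. *$b(s)\le C_0+1/(s-s_*)$ for $s>s_*$.*

*In particular, $F,F'\to\infty$ uniformly on $[s,\infty)$ for each $s>s_0$.*

*Proof.* Let $\zeta$ be smooth and nondecreasing, equal to $0$ for $s\le s_0$, to $e^{-1/(s-s_0)}$ just to the right of $s_0$, and to $1$ for $s\ge s_*$. Let $w$ be smooth, with $w=1/\Lambda$ for $s\le s_*$, $0\le w'\le1$ and $w\ge s-s_*$. Put $b=\zeta\,(C_0+1/w)$ and $F=\exp\int_{-\infty}^s b$.

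Only $b'+b^2\ge C_0b$ needs checking. For $s\ge s_*$ we have $b'\ge-w^{-2}$ and $b^2-C_0b\ge w^{-2}$. On a fixed neighbourhood of $s_0$ we have $b'\ge C_0b$. On the rest of $[s_0,s_*]$ we have $b'\ge0$, and $b\ge C_0$ for large $\Lambda$. ∎

In the next two lemmas, $L=\Delta_B+V$, where $V$ is a smooth vector field on a Riemannian surface $B$. "The diffusion" is the diffusion with generator $L$.

**Lemma 4 (transport).** *For all $C\ge1$ and $\eta\in(0,1)$ there is $\eta'>0$ with the following property. Let $(s,w)$ be coordinates on a box $\{-\eta\le s\le l,\ |w|\le\eta\}$, where $0<l\le C$. Suppose that on the box*
$$C^{-1}\le|\nabla s|^2\le C,\qquad Ls\ge-C,\qquad L(w^2)\le C,$$
*and that $Ls\ge1/\eta'$ where $s\ge\eta'$. Then the diffusion started at $(0,0)$ leaves the box through $\{s=l\}$ with probability at least $1-\eta$.*

*Proof.* Given $\varepsilon>0$, choose a smooth $\pi>0$ on $[-\eta,C]$ that equals $e^{2C^2(s+\eta)}$ near $[-\eta,0]$ and has $\int_0^C\pi<\varepsilon$. Put $\Pi(s)=\int_0^s\pi$. For small $\eta'$ we have
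$$L\Pi=\pi'|\nabla s|^2+\pi Ls\ge1$$
on the box. So the expected exit time is at most $\varepsilon$.

The function $w^2+\max(-s,0)^3$ vanishes at the starting point and is at least $\eta^3$ on the other three sides. Its image under $L$ is at most $10C$. Hence those sides have exit probability at most $10C\varepsilon/\eta^3$. ∎

We mostly use the following special case. Fix a function $s$ without critical points, and suppose that
$$L=\Delta_B+V_\Lambda+b_\Lambda\nabla s. \tag{1}$$
Here $V_\Lambda$ is bounded independently of $\Lambda$, and the functions $b_\Lambda\ge0$ tend to $\infty$ uniformly on compact subsets of $\{s_0<s\le s_*\}$. Then the diffusion *follows* each gradient arc of $s$ in $\{s_0\le s\le s_*\}$. This means that, started at the initial point of the arc, it reaches the terminal level of $s$ without leaving any prescribed neighbourhood of the arc, with probability tending to $1$ as $\Lambda\to\infty$. The convergence is uniform over compact families of arcs. To see this, apply Lemma 4 with $w$ constant along gradient lines.

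**Lemma 5 (a Harnack square).** *There are absolute constants $c_1\in(0,1)$ and $C_1$ with the following property. Let $\xi=(\xi_1,\xi_2)$ be coordinates on a neighbourhood $N$ of $z_*$, centred and orthonormal at $z_*$, and let $C<\infty$. Then there are a neighbourhood $N'$ of $z_*$ and a closed coordinate square $Q\subset N$ such that, for every $L$ satisfying*
$$L\xi_i\ge-C\ \text{ on }N,\qquad L\xi_i\le C+2/\xi_i\ \text{ on } N\cap\{\xi_i>0\}\qquad(i=1,2), \tag{2}$$
*the following hold.*

1. *From every point of $N'$, the diffusion hits $Q$ before leaving $N$ with probability at least $c_1$.*
2. *If $U>0$ and $|LU|\le CU$ on $N$, then $\max_QU\le C_1\min_QU$.*

*Proof.* The diffusion solves $d\xi=\Sigma(\xi)\,dW+(L\xi)\,d\tau$, where $W$ is a planar Brownian motion. The matrix $\Sigma$ is smooth, depends only on the metric and the coordinates, and satisfies $\Sigma(0)=\sqrt2\,I$. Let $p_0$ be the probability that both components of $\sqrt2\,W_1$ exceed $3$, and put $K=10/\sqrt{p_0}$. For small $\varepsilon$ take
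$$N'=\{|\xi|<\varepsilon\},\qquad Q=[\varepsilon,K\varepsilon]^2.$$

By (2), $L|\xi|^2\le20$ on a neighbourhood of $z_*$ independent of $L$. So from $N'$ the diffusion leaves $\{|\xi|<K\varepsilon\}$ by time $\varepsilon^2$ with probability at most $21/K^2<p_0/4$. Up to the earlier of this exit and time $\varepsilon^2$, the integral $\int(\Sigma-\sqrt2 I)\,dW$ is $O(\varepsilon^2)$ in $L^2$, and each drift integral is at least $-C\varepsilon^2$. Therefore, for small $\varepsilon$, the diffusion stays in this disc and lies in $Q$ at time $\varepsilon^2$ with probability at least $c_1=p_0/2$.

For the second assertion, rescale $[\varepsilon/2,2K\varepsilon]^2$ by $1/\varepsilon$. For small $\varepsilon$, $U$ then solves an equation whose leading coefficients are $C^1$-close to the identity and whose other coefficients are bounded by $5$. The Harnack inequality [GT, Corollary 8.21] applies with an absolute constant. ∎

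## 4. Focusing

### 4.1. The setting

Let $k\ge2$ and $A\ge1$. Let $a:\mathbb R\to(0,\infty)$ be smooth, with $a(r)=Ae^{kr}$ for $r\le2/k$. We assume:

**(I)** If $n\ge4$, then $a'/a$ is nondecreasing. Put $\kappa_a=(a'/a)^2$.

**(II)** If $n=3$, then $\kappa_a:=a''/a$ is nonincreasing and is at least $2(r+2/k)^{-2}$ for $r\ge0$. Moreover, for arbitrarily small $\varepsilon>0$, it equals $\varepsilon^2$ on some interval of length $3/\varepsilon$.

In both cases $a'>0$, and for $r\ge0$,
$$\frac{a''}a\ge\kappa_a,\qquad \Big(\frac{a'}a\Big)^2\ge\kappa_a,\qquad a\ge\Big(1+\frac{kr}2\Big)^2,\qquad \kappa_a\ge\frac{k^2}{2a^2}. \tag{3}$$
In case (II), the second inequality follows from $(a'^2-\kappa_aa^2)'\ge0$ and the third from Sturm comparison. Define
$$y(r)=\int_r^\infty a^{-2},\qquad \phi(r)=\int_r^\infty(1+\tau)\,a(\tau)^{-2}\,d\tau .$$
Then $y:\mathbb R\to(0,\infty)$ is a decreasing diffeomorphism, and
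$$\phi(r)\le k^{-1}(1+kr/2)^{-2}\qquad(r\ge0). \tag{4}$$

Let $B$ be the Cartan–Hadamard surface $\mathbb R^2$ with metric $g_B=dr^2+a^2dx^2$. Given $1\le r_2<R$, let $D=[0,R]\times[0,1]\subset B$. Call smooth functions $f_1,\dots,f_{n-2}\ge a$ on $D$ *admissible* if they equal $a$ for $r\le r_2$ and near $x=0$ and $x=1$, and satisfy
$$\operatorname{Hess}f_i\ge\kappa_af_i\,g_B,\qquad \langle\nabla\log f_i,\nabla\log f_j\rangle\ge\kappa_a\ \ (i\ne j),\qquad \partial_r\log f_i\ge \frac{a'}a. \tag{5}$$
By (3), the choice $f_i=a$ is admissible.

Consider the metric
$$g_B+\sum_i f_i^2\,d\theta_i^2\qquad\text{on }D\times\mathbb T. \tag{6}$$
By the warped product formulas [BO], its curvature operator is block diagonal, with blocks $-a''/a$, $-\operatorname{Hess}f_i/f_i$, and $-\langle\nabla\log f_i,\nabla\log f_j\rangle$ for $i<j$. So admissibility gives $\operatorname{Rm}\le-\kappa_a$. The Laplacian of (6) is $L+\sum f_i^{-2}\partial_{\theta_i}^2$, where
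$$L=\Delta_B+\sum_i\nabla\log f_i .$$
From now on the diffusion is that of $L$, stopped on $\partial D$. Since $Lr\ge2a'/a$,
$$L\phi\le-a^{-2},\qquad L(1/a)\le0. \tag{7}$$

By (4) and (7), the integral of $a^{-2}$ along the diffusion has expectation at most $1/k$. Let $E$ be a closed set off which all $f_i$ equal $a$. Until the diffusion hits $E$, its $x$-coordinate is a martingale with quadratic variation $2\int a^{-2}$. Hence
$$\mathbb P(x\text{ moves by }\delta/2\text{ before }E\text{ is hit})\le 8/(k\delta^2). \tag{8}$$

**Proposition 6 (focusing).** *Let $0<\delta<1/8$ and $k\delta^2\ge64$. For every sufficiently large $r_2$ there are $R>r_2$, admissible functions $f_i$, and a closed topological disc $Q\subset(r_2,R)\times(0,1)$ such that:*

1. *from every point $(1/k,x)$ with $\delta\le x\le1-\delta$, the diffusion hits $Q$ with probability at least $c_0:=c_1/4$;*
2. *if $U>0$ and $|LU|\le\kappa_aU$ on $D$, then $\max_QU\le C_1\min_QU$.*

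The following two observations are used in both cases of the proof.

*Initial stage.* By (7), the diffusion started at $r=1/k$ hits $r=0$ with probability at most $1/e$. Combine this with (8), and note that $1/e+1/8<1/2$. With probability at least $1/2$, the diffusion in Proposition 6 therefore stays in
$$\{r>0,\ \delta/2\le x\le1-\delta/2\} \tag{9}$$
until it hits $E$ or $\{r=R\}$.

*Convexity.* Call $s$ *level-convex* on a compact set if $ds\neq0$ and $\operatorname{Hess}s>0$ on $\ker ds$ there. In that case, for $C_0$ large, $\operatorname{Hess}s+2\,ds\,d\log a+C_0\,ds^2\ge c\,g_B$ with $c>0$. Consequently, whenever $G\ge0$ and $G''\ge C_0G'\ge0$,
$$\operatorname{Hess}\big(aG(s)\big)\ge\big(\kappa_aG(s)+cG'(s)\big)\,a\,g_B. \tag{10}$$
A function with $\partial_rs>0$ is level-convex wherever its level curves are graphs of either form
$$y(r)=Y(x)\ \text{ with }\ Y''>-a'/a,\qquad\text{or}\qquad r=Z(x)\ \text{ with }\ Z''<aa'. \tag{11}$$
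Indeed, $\operatorname{Hess}r=aa'\,dx^2$ and $\operatorname{Hess}x=-2(a'/a)\,dr\,dx$. On the tangent lines to these graphs, the Hessians of $Y(x)-y(r)$ and $r-Z(x)$ are therefore $(Y''+a'/a)\,dx^2$ and $(aa'-Z''+2Z'^2a'/a)\,dx^2$.

### 4.2. Proof of Proposition 6 for $n\ge4$

**Two functions.** Put $I=[\delta/4,1-\delta/4]$. Choose smooth $\psi,\chi:[0,1]\to[0,1]$ such that:

- $0\le\psi'\le1$, and $\psi'=1$ on $I$;
- $\chi$ has compact support in $(0,1)$, and $\chi=1$ near $\operatorname{supp}\psi'$.

Take $r_2$ so large that $y(r_2)\max|\chi''|<1$. Then choose $\varepsilon>0$, and after it $T>r_2$, so that
$$2\varepsilon\le y(r_2),\qquad \varepsilon\max|(\chi(1+\psi))''|<1,\qquad y(T)<\frac{\varepsilon\delta}8,\qquad (aa')(T)>\frac{\max|\psi''|}\varepsilon .$$
Let $\alpha$ be smooth and nondecreasing, equal to $0$ on $(-\infty,T]$ and to $1$ on $[T+1,\infty)$. Put $t_*=T+2$ and $R=t_*+1/\varepsilon+1$. Define $s$ on $D$, and $t$ on $\{\chi>0\}$, by
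$$s=\varepsilon\chi(x)(1+\psi(x))-y(r),\qquad y(r)=\chi(x)\;y\Big(t+\frac{\alpha(t)\psi(x)}\varepsilon\Big).$$
Both are smooth, with $\partial_rs>0$ and $\partial_rt>0$. The set
$$E=D\cap\{t\ge r_2\}=D\cap\{y(r)\le\chi(x)\,y(r_2)\}$$
is compact, lies in $\{r\ge r_2,\ 0<x<1\}$, and contains $\{s\ge0\}$. Since $a'/a\ge1$, (11) shows that $s$ is level-convex on $D$.

We claim that on $E$ the function $t$ is level-convex and $\langle\nabla s,\nabla t\rangle\ge0$. Near each point of $E$, one of two cases holds.

- *$\psi$ is constant.* The level curves of $t$ are $y(r)=c\chi(x)$ with $c\le y(r_2)$, so (11) applies. Both $\partial_xs$ and $\partial_xt$ have the sign of $\chi'$, so the inner product is positive.
- *$\chi=1$.* The level curves of $t$ are $r=t+\alpha(t)\psi(x)/\varepsilon$. Since $r\ge T$ where $\alpha(t)\ne0$, (11) applies. Also $dt=(\partial_rt)(dr-\alpha\psi'\,dx/\varepsilon)$ and $ds=a^{-2}dr+\varepsilon\psi'\,dx$, so
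$$\langle\nabla s,\nabla t\rangle=(\partial_rt)\,a^{-2}(1-\alpha\psi'^2)\ge0. \tag{12}$$

This proves the claim.

Call the curve $\{t=t_*,\ x\in\operatorname{int}I\}$ the *track*. It lies in the interior of $D$, and (12) shows that $\nabla s\perp\nabla t$ on a neighbourhood of it. Along the track, $s$ increases with $x$ and $s\ge\varepsilon-y(T)>0$. Let $z_*$ be its point with $x=1-\delta/3$, and put $s_*=s(z_*)$.

Consider the gradient arc of $t$ starting at $(r_2,x)$, where $\delta/2\le x\le1-\delta/2$. It satisfies $dx/dr=-\alpha\psi'/(\varepsilon a^2)$, so along it $x$ decreases by at most $y(T)/\varepsilon<\delta/8$. It therefore reaches the track at a point with $3\delta/8\le x\le1-\delta/2$, which lies before $z_*$.

**The metric.** Fix $C_0$ so that (10) holds for $s$ and $t$ on $E$. Let $F_1$ and $F_2$ be given by Lemma 3 for the intervals $[r_2,t_*]$ and $[0,s_*]$, with parameters $\Lambda_1$ and $\Lambda_2$. Put
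$$f_1=aF_1(t),\qquad f_2=aF_2(s),\qquad f_i=a\quad(i\ge3),$$
with $f_1=a$ off $E$. These functions are admissible. The Hessian condition in (5) follows from (10). The other two follow because $\nabla r$, $\nabla s$ and $\nabla t$ have nonnegative pairwise inner products. We have
$$L=L_0+b_1(t)\nabla t+b_2(s)\nabla s,$$
where $b_i=F_i'/F_i$ and $L_0$ is independent of $\Lambda_1,\Lambda_2$.

**The parameters.** Near $z_*$ use the coordinates
$$\xi_1=\frac{t-t_*}{|\nabla t|(z_*)},\qquad \xi_2=\frac{s-s_*}{|\nabla s|(z_*)}.$$
By orthogonality and Lemma 3(3), condition (2) holds on a small neighbourhood $N\subset(r_2,R)\times(0,1)$, with $N$ and $C$ independent of $\Lambda_1,\Lambda_2$. We may take $C\ge\max_D\kappa_a$. Lemma 5 provides $N'$ and $Q$, independent of $\Lambda_1,\Lambda_2$, and proves assertion 2.

Near any compact part of the track, put $w=t-t_*$. Then
$$L(w^2)=L_0(w^2)+2wb_1|\nabla t|^2,\qquad Ls=L_0s+b_2|\nabla s|^2,$$
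and $wb_1\le1+C_0|w|$. So Lemma 4 applies along the track, *uniformly in $\Lambda_1$*. Fix $\Lambda_2$ so large that the diffusion reaches $N'$ with probability at least $3/4$ from every point of the track with $\delta/3\le x\le1-2\delta/5$.

With $\Lambda_2$ fixed, $L$ has the form (1) for the function $t$. For large $\Lambda_1$, the diffusion follows the gradient arcs described above and lands on this part of the track with probability at least $3/4$.

The initial stage (9) ends at the initial point of one of those arcs. By the strong Markov property, $Q$ is hit with probability at least $\frac12\cdot\frac9{16}\,c_1\ge c_0$. ∎

### 4.3. Proof of Proposition 6 for $n=3$

Put $x_*=1-\delta/4$. Let $(\sigma,v)$ be global Fermi coordinates about the geodesic $\{x=x_*\}$. Thus $g_B=J^2d\sigma^2+dv^2$, we have $\sigma=r$ on that geodesic, and $v$ has the sign of $x-x_*$. Since $r$ is convex and $1$-Lipschitz,
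$$\sigma\le r\le\sigma+|v| .$$
Clairaut's relation along the geodesics $\sigma=\text{const}$ gives
$$|x-x_*|\le\int_\sigma^\infty\frac{a(\sigma)\,dr}{a\sqrt{a^2-a(\sigma)^2}}\le\frac\pi{2a'(\sigma)} .$$
By (3), $a'\to\infty$. So for large $r_2$ the half-plane $H=\{\sigma\ge r_2\}$ lies in $\{r\ge r_2,\ |x-x_*|<\delta/8\}$.

We define three functions and three compact families of gradient arcs.

**First family.** Let $s_1=y(r_2+3)\,x-y(r)$. It is level-convex by (11), and its gradient lines are the straight lines $dx/dr=y(r_2+3)$. The first arcs start on $\{s_1=0,\ \delta/2\le x\le1-\delta/2\}$ and end on $\{x=x_*\}$. Choose $W\ge1$ such that $|v|<W$ on all of them.

**Third family.** By (II), choose a small $\varepsilon$ and a number $\sigma_*$ such that $\kappa_a=\varepsilon^2$ on $[\sigma_*,R]$, where $R=\sigma_*+3/\varepsilon$. Note that $\sigma_*\to\infty$ as $\varepsilon\to0$. We require that the first arcs lie in $\{r<\sigma_*\}$ and that
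$$\varepsilon(W+1)\le\varepsilon_0/4, \tag{13}$$
where $\varepsilon_0\in(0,1)$ is an absolute constant fixed below.

Only the metric on the convex set $\{r\le R\}$ matters from now on. So we may change $a$ beyond $R$ and assume that $\kappa_a=\varepsilon^2$ on $[\sigma_*,\infty)$. Then $\{\sigma\ge\sigma_*\}$ is a half-plane of constant curvature $-\varepsilon^2$. Let $\mathrm d$ be the signed distance to its boundary, positive inside, and put $s_3=\sinh(\varepsilon \mathrm d)$. On this half-plane, $\operatorname{Hess}s_3=\varepsilon^2s_3\,g_B$.

The third arcs are the inward normal geodesics of length $1/\varepsilon$ starting on $\{\sigma=\sigma_*,\ |v|\le W+1\}$. By (13), they end within distance $\varepsilon_0/(2\varepsilon)$ of the point $z_*$ with $(r,x)=(\sigma_*+1/\varepsilon,x_*)$.

**Second family.** Let $s_2=\sigma-r_2-1+\eta e^{jv}$. The vector $X=\partial_v-\eta je^{jv}\partial_\sigma$ spans $\ker ds_2$. We have $\operatorname{Hess}\sigma(\partial_v,\partial_v)=0$ and $\operatorname{Hess}\sigma(\partial_v,\partial_\sigma)=-J_v/J$. Hence, on $D$,
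$$\operatorname{Hess}s_2(X,X)=\eta e^{jv}\big(j^2+2jJ_v/J\big)+O(\eta^2).$$
Choose $j$ large and then $\eta>0$ small. Then $s_2$ is level-convex on $D$, and $D\cap\{s_2\ge0\}\subset H$.

The second arcs are the gradient arcs of $s_2$ from $\{s_2=0,\ |v|\le W\}$ to $\{\sigma=\sigma_*+1\}$. For $\eta=0$ they are curves $v=\text{const}$. So for small $\eta$ they lie in $\{|v|<W+1\}$.

All three families lie in the interior of $D$.

**The metric.** Apply Lemma 3 with $s_0=0$ to obtain $F_1,F_2,F_3$, with parameters $\Lambda_1,\Lambda_2,\Lambda_3$. For $i=1,2$, take $s_*>\max_Ds_i$ and $C_0$ as in (10). For $i=3$, take $s_*=\sinh1$ and $C_0=1$. Put $G_i=F_i-1$. Let $\chi:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1/2]$ and to $0$ on $[1,\infty)$. Define
$$\tilde f=a\big[1+\chi(v)G_1(s_1)+G_2(s_2)\big],\qquad f_1=f=\tilde f+G_3(s_3).$$

The inequality $\operatorname{Hess}f\ge\kappa_af\,g_B$ is linear in $f$, so we examine the terms separately. It holds for $a$, and for $aG_2(s_2)$ by (10). It holds for $G_3(s_3)$ because $G_3''\ge0$ and $s_3G_3'\ge G_3$. It holds for $a\chi G_1(s_1)$ except possibly on
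$$D\cap\{s_1\ge0,\ 0\le v\le1\}.$$
On this set $r\ge r_2+3$, so $\sigma\ge r_2+2$ and $s_2\ge1$. The surplus $c\,aG_2'(s_2)$ in (10) therefore absorbs the error once $\Lambda_2$ is large in terms of $\Lambda_1$.

By construction, $f=a$ for $r\le r_2$ and near $x=0$ and $x=1$. Finally, $f_{rr}\ge(a''/a)f$ gives $af_r-a'f\ge0$. Thus $f$ is admissible.

**The parameters.** The strip (9) misses $H$, so the initial stage ends at the initial point of a first arc. We choose $\Lambda_1,\Lambda_2,\Lambda_3$ large, in that order, so that each of the following steps has probability at least $0.9$.

1. Near the first arcs, and until the diffusion meets $\{s_2=0\}$, it is governed by $aF_1(s_1)$. This generator has the form (1). The first arcs end in $\{s_2\ge1\}$, so the diffusion meets $\{s_2=0\}$ at a point with $|v|<W$.
2. Until it meets $\{\sigma=\sigma_*\}$, it is governed by $\tilde f=a(\chi G_1+F_2)$. For fixed $\Lambda_1$, this generator has the form (1) for $s_2$, with coefficient $F_2'/(\chi G_1+F_2)$. So the diffusion meets $\{\sigma=\sigma_*\}$ at a point with $|v|<W+1$.
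3. For fixed $\Lambda_1,\Lambda_2$, the full generator
$$L=\Delta_B+\frac{\nabla\tilde f}f+\frac{F_3'}f\,\nabla s_3 \tag{14}$$
has the form (1) for $s_3$, because $F_3\le f\le F_3\max\tilde f$. So the diffusion comes within distance $\varepsilon_0/\varepsilon$ of $z_*$.

To finish, rescale the metric by $\varepsilon^2$ and the generator by $\varepsilon^{-2}$. Let $N$ be the ball of rescaled radius $1/2$ about $z_*$. Put $\xi_1=\varepsilon \mathrm d-1$. Let $\xi_2$ be $\cosh1$ times the rescaled arclength coordinate of the foot point on $\{\sigma=\sigma_*\}$, normalized to vanish at $z_*$. This is one fixed coordinate neighbourhood in the hyperbolic plane.

For large $\Lambda_3$, the middle term of (14) has rescaled norm at most $1$ on $N$. The last term annihilates $\xi_2$ and contributes nonnegatively to the drift of $\xi_1$. Where $\xi_1>0$, this contribution is at most
$$\cosh(1+\xi_1)\Big(1+\frac1{\sinh(1+\xi_1)-\sinh1}\Big)\le3+\frac2{\xi_1}.$$
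So (2) holds with an absolute constant $C\ge1$. Lemma 5 gives $Q$ and $N'$, and we let $\varepsilon_0$ be the radius of a closed ball about $z_*$ contained in $N'$. It is an absolute constant, as required in (13).

Assertion 1 follows because $\frac12(0.9)^3c_1\ge c_0$. Assertion 2 follows because $\kappa_a=\varepsilon^2$ on $N$. ∎

## 5. An estimate for positive solutions

Focusing describes only a fixed fraction of the paths. Planarity turns it into an estimate for all positive solutions. Fencing in a point by diffusion paths is a classical two-dimensional device; compare [N].

**Proposition 7.** *In Proposition 6, suppose also that*
$$\gamma\ge1,\qquad k\ge2\gamma,\qquad k\delta^2\ge32/c_0,\qquad r_1\ge1,\qquad a(r_2)\ge8a(r_1)/c_0 .$$
*Let $U>0$ satisfy $|LU|\le\gamma a^{-2}U$ on $D$, and put $U^*(x)=\max_{0\le r\le1/k}U(r,x)$. Then, for $4\delta\le x\le1-4\delta$,*
$$U(r_1,x)\le\frac{C_2}{\min(x,1-x)}\int_0^1U^*+\frac{\phi(r_1)}{\phi(0)}\max_{r=0}U,$$
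*where $C_2$ is an absolute constant.*

*Proof.* Fix $x_-\in[\delta,x-\delta]$ and $x_+\in[x+\delta,1-\delta]$, and start the diffusion at $(1/k,x_\pm)$. Each of the following events has probability at most $c_0/4$.

- *The path meets the segment $\Gamma=[0,r_1]\times\{x\}$.* Before the path reaches $r=r_2$, this has probability at most $2/(k\delta^2)$, as in (8). Afterwards it has probability at most $a(r_1)/a(r_2)$, by (7).
- *The integral of $\gamma a^{-2}$ along the path exceeds $2/c_0$.* Its expectation is at most $\gamma/k\le1/2$.
- *The positive supermartingale $U\exp(-\int\gamma a^{-2})$ exceeds $4/c_0$ times its initial value.*

The diffusion hits $Q$ with probability at least $c_0$. So there is a path from $(1/k,x_\pm)$ to $Q$ that avoids $\Gamma\cup\partial D$ and along which $U\le(4/c_0)e^{2/c_0}U^*(x_\pm)$.

By (3), $\gamma a^{-2}\le\kappa_a$, so the Harnack inequality holds on $Q$. The union of the two paths, $Q$, and the segments $[0,1/k]\times\{x_\pm\}$ contains a simple arc from $(0,x_-)$ to $(0,x_+)$. This arc avoids $\Gamma$ and meets $\partial D$ only at its endpoints. On it,
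$$U\le m:=C\big(U^*(x_-)+U^*(x_+)\big)$$
with $C$ absolute. Together with $\{0\}\times[x_-,x_+]$, the arc bounds a Jordan domain. This domain contains $(r_1,x)$, because the arc avoids $\Gamma$.

Since $\gamma\phi\le1/2$, (7) shows that $\phi$ and $1+2\gamma\phi$ are positive supersolutions of $L+\gamma a^{-2}$. The function $U$ is a subsolution. On the boundary of the Jordan domain,
$$U\le m(1+2\gamma\phi)+\frac{\phi}{\phi(0)}\max_{r=0}U .$$
By the maximum principle, applied to the ratio of the two sides, the inequality holds inside. Evaluate it at $(r_1,x)$ and average over $x_-$ and $x_+$. Their ranges have lengths at least $x/2$ and $(1-x)/2$. ∎

## 6. Coordinates adapted to two measures

**Lemma 8.** *Let $\omega_p,\omega_q$ be probability measures on $S$ with smooth positive densities. Put $m=d\omega_p/d\omega_q$ and $\beta=\max(m-4,0)$. There is a smooth embedding $[0,1]\times\mathbb T\to S$ such that, in the resulting coordinates $(x,\theta)$:*

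1. *$\omega_q=\ell\,dx\,d\theta$ for a constant $\ell$;*
2. *$\operatorname{supp}\beta\subset\{0<x<1\}$;*
3. *$\displaystyle\int_0^1\frac{\beta(x,\theta)}{\min(x,1-x)}\,dx\le6$ for every $\theta\in\mathbb T$.*

*Proof.* The torus $\mathbb T$ embeds as a hypersurface in $\mathbb R^{n-1}$, so $[0,1]\times\mathbb T$ embeds in $S$. We modify such an embedding in four steps. Note that $\omega_q(m<4)\ge3/4$ and $\int\beta\,d\omega_q\le1$.

*Step 1.* The complement of $O=\{1/3<x<2/3\}$ is a proper compact subset of the sphere. After composing the embedding with a diffeomorphism of $S$, we may assume that this complement lies in a small ball contained in $\{m<4\}$, of $\omega_q$-measure less than $1/8$. Then $\operatorname{supp}\beta\subset O$, and the image of the embedding has measure $\ell\in[7/8,1]$. Let $\eta>0$ be the smaller of $\omega_q(x\le1/3)$ and $\omega_q(x\ge2/3)$.

*Step 2.* By Vitali's covering theorem, choose finitely many pairwise disjoint closed balls in $O$, forming three families:

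- $\mathcal D_0$ lies in $\{m>4\}$ and carries all but at most $\eta$ of the measure $\beta\,\omega_q$;
- $\mathcal D_-$ and $\mathcal D_+$ lie in $\{m<4\}$, and each has $\omega_q$-measure at least $1/4$.

In a connected manifold of dimension at least two, a compactly supported diffeomorphism can move finitely many disjoint smooth closed balls into any prescribed nonempty open sets: shrink the balls and move their centres. So, changing the embedding only inside $O$, we may assume that $x<0.4$ on $\mathcal D_-$, that $0.4<x<0.6$ on $\mathcal D_0$, and that $x>0.6$ on $\mathcal D_+$.

*Step 3.* Apply the Knothe rearrangement for $\omega_q/\ell$. That is, replace $x$ by its distribution function, and replace each $\theta_i$ by its conditional distribution function given $x,\theta_1,\dots,\theta_{i-1}$, taken modulo $1$. This smooth change of coordinates gives assertion 1. Now $\min(x,1-x)$ is at least $1/4$ on $\mathcal D_0$ and at least $\eta$ on $O$. So the continuous function $\Phi=\beta/\min(x,1-x)$ satisfies
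$$\iint\Phi\,dx\,d\theta\le(4+1)/\ell<6 .$$

*Step 4.* Let $e\in\mathbb R^{n-2}$ have rationally independent components. As $j\to\infty$,
$$\int_0^1\Phi(x,\theta+jxe)\,dx\longrightarrow\iint\Phi\qquad\text{uniformly in }\theta .$$
For trigonometric polynomials in $\theta$ with coefficients continuous in $x$, this is the Riemann–Lebesgue lemma. The general case follows by uniform approximation. The shear $(x,\theta)\mapsto(x,\theta+jxe)$ preserves assertions 1 and 2, and gives assertion 3 for large $j$. ∎

## 7. Attaching a warped shell

Let $h$ be a metric on $S$ whose curvature operator has norm at most $K_h$. The warped product formulas give
$$\operatorname{Rm}(dr^2+a^2h)\le-\min\big(a''/a,\ (a'/a)^2\big)+K_h\,a^{-2}. \tag{15}$$
We now pass from an arbitrary $\kappa$-ball to a metric of this form while barely changing harmonic measure.

**Lemma 9.** *Let $\Omega$ be a $\kappa$-ball of radius $R_0$ and $h$ a metric on $S=\partial\Omega$. Let $\omega_p,\omega_q$ be the harmonic measures of two interior points. There is $A\ge1$ such that, for all large $k$, $\Omega$ extends to a $\kappa$-ball of radius $R_1\le R_0+3$ with the following properties, where $r=\rho-R_1$.*

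1. *For $-1/k\le r\le0$, the metric is $dr^2+A^2e^{2kr}h$.*
2. *Continue the metric smoothly over any interval $0\le r\le r_1$ as $dr^2+a^2h$, with $a'/a$ nondecreasing. Then every positive harmonic function on the resulting ball satisfies*
$$\tfrac12u(z)\le\int_Su(r,\cdot)\,d\omega_z\le2u(z)\qquad(z\in\{p,q\},\ 0\le r\le r_1). \tag{16}$$

*Proof.* **The metric.** Near $\partial\Omega$, write the metric as $dt^2+g_t$ with $t\le0$. Extend $g_t$ smoothly to all $t\ge0$ so that $\partial_tg_t>0$ and $g_t=A^2e^{2(t-3)}h$ for $t\ge1$. To do so, take any short smooth extension, choose $A$ so that $A^2e^{-6}h$ dominates it, and interpolate with a nondecreasing cutoff.

Let $\mu_0$ be smooth and nondecreasing, zero for $t\le0$, positive for $t>0$, and equal to $1$ for $t\ge2$. Require also $\dot\mu_0\ge C'\mu_0$ on $[0,1]$, where $C'$ is fixed below. Put $\mu=(k^2-1)\mu_0$ and $\lambda=\sqrt{1+\mu}$. On $0\le t\le3$ use the metric
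$$\lambda^{-2}dt^2+g_t .$$
With $d\rho=dt/\lambda$, assertion 1 holds.

**Curvature.** Let $\mathcal S=\frac12g_t^{-1}\partial_tg_t>0$ and $\nu=\lambda\partial_t$. Write a bivector as $\alpha+\nu\wedge X$, with $\alpha$ and $X$ tangent to $S$. By the Gauss, Codazzi and Riccati equations, the curvature form on this bivector is
$$\operatorname{Rm}_{g_t}(\alpha,\alpha)-\lambda^2\langle(\wedge^2\mathcal S)\alpha,\alpha\rangle+2\lambda\,\mathcal C(\alpha,X)-\lambda^2\langle(\dot{\mathcal S}+\mathcal S^2)X,X\rangle-\lambda\dot\lambda\langle \mathcal SX,X\rangle ,$$
where $\mathcal C$ does not depend on $\lambda$. Note that $0\le\lambda-1\le\mu$. So on $0\le t\le1$ this expression exceeds its value for $\lambda\equiv1$ by at most
$$-2c\mu|\alpha|^2+C\mu|\alpha||X|+C\mu|X|^2-c\dot\mu|X|^2 ,$$
where $c,C>0$ depend only on the family $g_t$. Fix $C'$ so large that this is at most $-c\mu(|\alpha|^2+|X|^2)$.

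By continuity, $\operatorname{Rm}<-\kappa(\rho)$ then holds on some interval $0\le t\le t_0$, for all $k$. On $[t_0,3]$ the curvature tends uniformly to $-\infty$ as $k\to\infty$, by the estimate above for $t\le1$ and by (15) for $t\ge1$. So we have a $\kappa$-ball for large $k$.

**Harmonic measure.** A continuation as in assertion 2 amounts to a nondecreasing continuation of $\lambda$ beyond $t=3$, with $a=Ae^{t-3}$ and $a'/a=\lambda$. All estimates below are uniform in this continuation and in the level $t=T\ge3$ under consideration.

Write $dA_{g_t}=J_t\,dA_{g_0}$ and $\omega_z=P\,dA_{g_0}$. The density $P$ is smooth and positive, by Hopf's lemma. For a function $c(t)$ with values in $[0,2]$, put
$$w(t,\cdot)=\int_t^T\frac{c(\tau)\,P}{\lambda(\tau)J_\tau}\,d\tau .$$
Then
$$\Delta w=-\frac{\lambda\dot c\,P}{J_t}+\int_t^T\frac{c(\tau)}{\lambda(\tau)}\,\Delta_{g_t}\Big(\frac P{J_\tau}\Big)d\tau .$$
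We have $|\Delta_{g_t}(P/J_\tau)|\le Ce^{-2t-(n-1)\tau}$. Since $\lambda$ is nondecreasing, the integral is at most $C''e^{-2t}P/(\lambda J_t)$ in absolute value, with $C''$ independent of $k$.

Choose $c(0)=1$ and $\dot c=\pm C''e^{-2t}\lambda^{-2}$. By dominated convergence, $|c-1|\le1/4$ for large $k$. The two signs give $\Delta w\le0$ and $\Delta w\ge0$, respectively.

Dominated convergence also gives $w(0,\cdot)\to0$ in $C^3(S)$ as $k\to\infty$. So, by Schauder estimates, its harmonic extension $\hat w$ to $\Omega$ satisfies $|\partial_t\hat w|\le P/4$ on $\partial\Omega$ for large $k$. Green's identity in the shell $\{0\le t\le T\}$ and in $\Omega$ gives
$$\int_{\{0\le t\le T\}}u\,\Delta w=-c(T)\int_Su|_{t=T}\,d\omega_z+u(z)+\int_{\partial\Omega}u\,\partial_t\hat w\,dA_{g_0}.$$
The last term is at most $u(z)/4$ in absolute value. Using both signs, we obtain
$$\tfrac35u(z)\le\int_S u|_{t=T}\,d\omega_z\le\tfrac53u(z),$$
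which implies (16). ∎

## 8. Proof of Proposition 2

We make the following choices in order.

**1. Coordinates.** Apply Lemma 8 to the harmonic measures $\omega_p,\omega_q$ of $\Omega$. Choose $\delta\in(0,1/8)$ with $\operatorname{supp}\beta\subset\{4\delta\le x\le1-4\delta\}$. Choose a metric $h$ on $S$ that equals $dx^2+\sum d\theta_i^2$ on $[0,1]\times\mathbb T$.

**2. A smoothing kernel.** Choose a smooth, even, strictly positive probability density $\zeta$ on $\mathbb T$ with $\beta\le\zeta*\beta+1$, where the convolution is in $\theta$. A heat kernel at small time will do. Choose $\gamma\ge1$ with $\sum_i|\partial_{\theta_i}^2\zeta|\le\gamma\zeta$.

**3. The transition.** Apply Lemma 9 with $k$ so large that
$$k\ge2\gamma,\qquad k\delta^2\ge32/c_0,\qquad k^2\ge4K_h,\qquad k^2>3\max_{[0,R_0+5]}\kappa .$$
If $n=3$, require also $k^2>3\sup\kappa$. Continue the metric as $dr^2+A^2e^{2kr}h$ up to $r=2/k$.

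**4. The radius $r_1$.** Harnack's inequality in the ball $\{r\le2/k\}$ gives a constant $C'$ with $\max_{r=0}u\le C'u(q)$ for all positive harmonic $u$. We also have $\phi(0)\ge\int_0^{1/k}A^{-2}e^{-2kr}dr$. So, by (4), we can fix $r_1\ge1$ such that
$$C'\phi(r_1)/\phi(0)\le1 \tag{17}$$
for every function $a$ as in Section 4.1.

**5. The function $a$.** Choose $a$ as in Section 4.1, with $\kappa_a(r)\ge3\kappa(R_1+r)$ for all $r\ge0$ and with $a'/a$ nondecreasing on $[0,r_1]$. If $n\ge4$, let $a'/a$ grow fast enough. If $n=3$, let $a''/a$ equal $k^2$ up to $r_1$ and then decrease to zero along a sufficiently slow smooth staircase. This is possible because $\kappa\to0$.

**6. The focusing shell.** Apply Proposition 6 with $r_2$ large enough for Proposition 7. On $[0,R]\times S$, use the metric (6) over $[0,1]\times\mathbb T$, and the metric $dr^2+a^2h$ elsewhere. These fit together smoothly.

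By (3), (5) and (15), this shell satisfies $\operatorname{Rm}\le-\kappa_a/2<-\kappa(\rho)$. We have therefore extended $\Omega$ to a $\kappa$-ball of radius $R_1+R\ge R_0+1$.

Let $u$ be a positive harmonic function on this ball. For $\theta\in\mathbb T$, define $U_\theta(r,x)=(\zeta*u)(r,x,\theta)$ on $D$. Since $Lu=-\sum f_i^{-2}\partial_{\theta_i}^2u$ and $f_i\ge a$, we have
$$|LU_\theta|\le\gamma a^{-2}U_\theta .$$

On $\{-1/k\le r\le2/k\}$ the sectional curvature is at least $-2k^2$. The Cheng–Yau gradient estimate [CY], applied on balls of radius $1/k$, gives $|\nabla\log u|\le C(n)k$ for $0\le r\le1/k$. Hence $U_\theta^*\le C_3\,U_\theta(1/k,\cdot)$, with $C_3$ depending only on $n$. Proposition 7 and (17) now give, for $4\delta\le x\le1-4\delta$,
$$U_\theta(r_1,x)\le\frac{C_2C_3}{\min(x,1-x)}\int_0^1U_\theta(1/k,x')\,dx'+u(q).$$

Multiply by $\ell\beta(x,\theta)$ and integrate in $x$ and $\theta$. By Lemma 8(3), the bound $\int\beta\,d\omega_q\le1$, and (16),
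$$\ell\iint U_\theta(r_1,x)\,\beta\,dx\,d\theta\le6C_2C_3\int_Su(1/k,\cdot)\,d\omega_q+u(q)\le(12C_2C_3+1)\,u(q).$$

Finally, $\omega_p\le(4+\beta)\,\omega_q$ and $\beta\le\zeta*\beta+1$. Using (16) again and the evenness of $\zeta$,
$$\begin{aligned}u(p)&\le2\int_Su(r_1,\cdot)\,d\omega_p\\&\le10\int_Su(r_1,\cdot)\,d\omega_q+2\ell\iint U_\theta(r_1,x)\,\beta\,dx\,d\theta\\&\le(22+24C_2C_3)\,u(q).\end{aligned}$$
The constant depends only on $n$. This proves Proposition 2, and with it Theorem 1. ∎
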